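\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\newtheorem{obse}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{R})}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\osc}{\operatorname{osc}}

\title{From smooth foliations to algebraic Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
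We determine which Anosov foliations in dimension $3$ can be smoothed. If the weak stable foliation of an Anosov flow on a closed $3$-manifold is homeomorphic to a $C^2$ foliation, then, up to finite cover and orbit equivalence, the flow is a suspension or a geodesic flow. The same holds if the tangent plane field of the foliation is a uniform limit of tangent plane fields of $C^2$ foliations. In particular, every closed hyperbolic $3$-manifold with an Anosov flow carries a minimal taut foliation which is $C^{1+\alpha}$ for every $\alpha<1$, and which can be neither conjugated to nor approximated by $C^2$ foliations.
\end{abstract}

\maketitle

\section{Introduction}

An Anosov flow $\Phi$ on a closed $3$-manifold $M$ comes with a weak stable foliation $F^s$, which is taut and of class $C^1$. The lift of $F^s$ to the universal cover has a leaf space $\cL$, a simply connected and possibly non-Hausdorff $1$-manifold on which $\pi_1(M)$ acts. For suspensions of toral automorphisms and geodesic flows of hyperbolic surfaces, this action is projective and $F^s$ is analytic. Conversely, \'E. Ghys \cite{Gh} proved that if $F^s$ is $C^2$, then $\Phi$ is essentially one of these examples.

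Ghys' theorem concerns the smooth structure in which the flow is hyperbolic. It does not exclude that $F^s$ becomes smooth after a homeomorphism or a small perturbation. This leaves the following problem.

\begin{ques}\label{q.main}
For which Anosov flows is $F^s$ homeomorphic to a $C^2$ foliation? For which of them can $F^s$ be approximated by $C^2$ foliations?
\end{ques}

We answer both parts, the first one under weaker regularity assumptions. All our flows are smooth and all our manifolds are connected.

\begin{defi}
An Anosov flow is called \emph{algebraic} if its lift to some finite cover is orbit equivalent either to the suspension of a hyperbolic automorphism of $\mathbb{T}^2$, or to the diagonal flow on a compact quotient of the universal cover of $\PSL$.
\end{defi}

\begin{defi}
A $C^1$ diffeomorphism $h$ between intervals is of class $C^{1+ac}$ if $h'$ is locally absolutely continuous. It is of class $C^{1+z}$ if $h'$ is in the little Zygmund class, meaning that $h'(x+t)+h'(x-t)-2h'(x)=o(t)$ locally uniformly in $x$.
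\end{defi}

Both classes contain $C^2$, and the first one contains $C^{1+\mathrm{Lip}}$.

\begin{theorem}\label{t.conj}
Let $\Phi$ be an Anosov flow on a closed $3$-manifold $M$. Suppose that the topological manifold $\cL$ has an atlas of class $C^{1+ac}$ (resp. $C^{1+z}$) in which $\pi_1(M)$ acts by diffeomorphisms of the same class. Then $\Phi$ is algebraic.

In particular, if $F^s$ is homeomorphic to a $C^2$ foliation, then $\Phi$ is algebraic.
\end{theorem}

\begin{theorem}\label{t.approx}
Let $\Phi$ be a non-algebraic Anosov flow on a closed $3$-manifold. There exists $\epsilon>0$ such that no $C^2$ foliation has a tangent plane field which is everywhere $\epsilon$-close to that of $F^s$.
\end{theorem}

The regularity in Theorem~\ref{t.conj} is sharp. By a theorem of M. Asaoka \cite{As08}, every transitive Anosov flow in dimension $3$ is orbit equivalent to a smooth volume preserving one. By a theorem of S. Hurder and A. Katok \cite{HK}, the weak foliations of the latter flow are $C^1$ with derivative in the big Zygmund class, which is defined by replacing $o(t)$ with $O(t)$ above. In particular, they are $C^{1+\alpha}$ for every $\alpha<1$. Since Anosov flows on hyperbolic manifolds are transitive \cite{Br} and never algebraic, we obtain:

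\begin{coro}\label{c.hyp}
Every closed hyperbolic $3$-manifold supporting an Anosov flow carries a minimal taut foliation $F$ such that:
\begin{enumerate}
\item $F$ is of class $C^{1+\alpha}$ for every $\alpha<1$,
\item $F$ is not homeomorphic to a foliation of class $C^{1+\mathrm{Lip}}$,
\item $TF$ is not a uniform limit of tangent plane fields of $C^2$ foliations.
\end{enumerate}
\end{coro}

This applies to infinitely many rational homology spheres, such as the hyperbolic integral surgeries on the figure-eight knot \cite{Go}. We do not claim that these manifolds have no smooth taut foliation at all.

Let us explain the difficulty and the method. In a smooth structure on $\cL$ that is unrelated to the flow, the holonomy of a periodic orbit may be tangent to the identity. Uniform expansion, bounded distortion and linearizing coordinates are then all unavailable. We replace them with a counting argument, which can be phrased in the setting of F. B\'eguin and I. Iakovoglou \cite{BI}. Developing an idea of T. Marty, they build a flow from its bifoliated plane by taking as universal cover the space $W^+$ of positively oriented stable segments (see also \cite{BFM}). The group acts properly and cocompactly on $W^+$, so every stable segment, however short, can be moved into a fixed compact set, and this makes no reference to derivatives on $\cL$. We cut the stable side of a rectangle into short segments and move each of them in this way. Properness implies that the resulting images of the unstable side overlap a bounded number of times. This is enough to control cross-ratios, and thus to construct an invariant projective structure on $\cL$. Cocompactness is then used to identify $W^+$ with the universal cover of $\PSL$, unless the flow is a suspension.

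Finally, we discuss earlier work. Rigidity under the assumption that $F^s$ itself is regular is due to Hurder and Katok \cite{HK} for volume preserving flows, and to Ghys \cite{Gh} in general. Asaoka \cite{As06} extended it to smooth foliations with a tangent flow that uniformly contracts the normal bundle. Smooth foliations that are only homeomorphic to an Anosov foliation were classified by Ghys and V. Sergiescu \cite{GS} on torus bundles and by Ghys \cite{Gh} on circle bundles, two cases in which the flow is algebraic from the start. For non-transitive flows, the $C^2$ case of Theorem~\ref{t.conj} follows from a theorem of G. Duminy \cite{CC02}. To our knowledge, Question~\ref{q.main} was open for transitive flows in general, and in particular for all Anosov flows on hyperbolic manifolds.

Foliations that cannot be smoothed were constructed by other methods in \cite{CC88,KK}, using compact leaves, and in \cite{BNR}, using incompressible tori. Corollary~\ref{c.hyp} involves neither. It also shows that, even on hyperbolic manifolds, the approximation theorems of \cite{Bo,KR} for non-smooth foliations cannot be reduced to that of Y. Eliashberg and W. Thurston \cite{ET} by first smoothing the foliation.

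Several of our ingredients are borrowed. The plan of constructing projective structures on unstable leaves and comparing them along stable leaves is due to Ghys, and it was adapted to expanding groups of analytic circle diffeomorphisms by B. Deroin \cite{De}. The cross-ratio estimates are standard in one-dimensional dynamics \cite{MS}. The classification of Anosov flows with a transversely projective weak foliation is due to T. Barbot \cite{Ba}; we include a proof, since our projective structure is a priori only topological. Section~\ref{s.approx} is a shadowing argument in the spirit of \cite{KM,BoM}.

\section{Preliminaries}

Throughout the paper, $\Phi=(\varphi^t)_{t\in\R}$ is an Anosov flow on a closed $3$-manifold $M$ and $\Gamma=\pi_1(M)$. The hypotheses of our theorems pass to finite covers, so we assume that the strong stable and strong unstable bundles are oriented. We fix a metric in which the flow contracts the first of these bundles and expands the second one, strictly and exponentially. The lifted flow on the universal cover $\wM$ is also denoted by $\varphi^t$. We write $W^{ss}(x)$ and $W^{uu}(x)$ for the strong leaves of $x\in\wM$, and $W^{uu}_r(x)$ for the arc of radius $r$ centered at $x$.

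\subsection{The bifoliated plane and the leaf space}

Let $\pi:\wM\to\cP$ be the projection to the orbit space. The space $\cP$ is a plane, and the weak foliations project to two transverse foliations of $\cP$ by lines. A \emph{rectangle} is a closed disk of $\cP$ on which these two foliations form a product. We denote by $\lambda$ both projections $\wM\to\cL$ and $\cP\to\cL$. The following facts are classical (see \cite{Ba,Fe94,BM,FH}).

\begin{prop}\label{p.classical}
\leavevmode
\begin{enumerate}
\item A curve in $\wM$ transverse to the weak stable foliation meets each leaf at most once. In particular, $\lambda$ embeds every unstable leaf of $\cP$ as an open interval of $\cL$.
\item The map $\pi$ sends each strong leaf homeomorphically onto a leaf of $\cP$.
\item If two unstable leaves of $\cP$ both meet two stable leaves, then these four leaves bound a rectangle.
\item Weak leaves in $\wM$ are planes with trivial or infinite cyclic stabilizer. Each of them contains at most one lift of a periodic orbit.
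\item There is a finite set of periodic orbits whose weak unstable leaves have a dense union in $M$.
\item If $\Phi$ is transitive, then every weak unstable leaf is dense in $M$. Otherwise, $\Phi$ has a wandering point.
\end{enumerate}
\end{prop}

We will also use the following criterion.

\begin{theorem}[S. Fenley, Theorem 5.1 of \cite{Fe98}]\label{t.fenley}
Suppose that $\cP$ contains a non-trivial stable segment such that all the unstable leaves through this segment meet the same set of stable leaves. Then $\Phi$ is orbit equivalent to the suspension of a hyperbolic toral automorphism.
\end{theorem}

\subsection{The space of stable segments}

As in \cite{BI}, let $W^+$ be the set of pairs $(x,y)\in\cP^2$ such that $y\neq x$ lies on the positive stable half-leaf of $x$. We identify such a pair with the stable segment from $x$ to $y$. The space $W^+$ is homeomorphic to $\R^3$ (Section 3.1 of \cite{BI}).

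Given $\delta>0$ and $x\in\wM$, let $x^+$ be the point of $W^{ss}(x)$ at distance $\delta$ from $x$ along the leaf, in the positive direction.

\begin{lemm}\label{l.segments}
The map $x\mapsto(\pi(x),\pi(x^+))$ is an equivariant homeomorphism from $\wM$ to $W^+$. It sends the orbit of $x$ onto the set of segments starting at $\pi(x)$. In particular, $\Gamma$ acts freely, properly and cocompactly on $W^+$.
\end{lemm}

\begin{proof}
The map is continuous and equivariant. Since the flow contracts strong stable arcs strictly and exponentially, $t\mapsto\pi((\varphi^tx)^+)$ is an increasing bijection from $\R$ to the open positive stable half-leaf of $\pi(x)$. Our map is therefore a continuous bijection between $3$-manifolds, hence a homeomorphism.
\end{proof}

\subsection{Distortion of cross-ratios}

For a quadruple $q=(a,b,c,d)$ of real numbers with $a<b<c<d$, we put
$$\cro(q)=\log\frac{(c-b)(d-a)}{(b-a)(d-c)}.$$
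Let $h$ be an increasing $C^1$ diffeomorphism defined on a compact interval $K$, and let $f=\log h'$. For an interval $J\subset K$, we put
$$\Delta_h(J)=4\inf_{A}\sup_J|f-A|+(\osc_Jf)^2,$$
where $A$ runs over affine functions and $\osc_Jf=\sup_Jf-\inf_Jf$. A family of intervals has \emph{multiplicity at most $m$} if no point belongs to more than $m$ of its members.

\begin{lemm}\label{l.distortion}
\leavevmode
\begin{enumerate}
\item For every quadruple $q$ in $J$, we have $|\cro(h(q))-\cro(q)|\leq\Delta_h(J)$.
\item Suppose that $h$ is $C^{1+ac}$ or $C^{1+z}$, and fix $m$. Consider the supremum of $\sum_n\Delta_h(J_n)$ over all countable families $(J_n)$ of intervals in $K$ of multiplicity at most $m$ and of lengths at most $\eta$. This supremum is finite for every $\eta$, and it tends to $0$ with $\eta$.
\end{enumerate}
\end{lemm}

\begin{proof}[Proof of Item (1)]
For $x<y$ in $J$, let $L(x,y)=\log\frac{h(y)-h(x)}{y-x}$. Then
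$$\cro(h(q))-\cro(q)=L(b,c)+L(a,d)-L(a,b)-L(c,d).$$
The number $L(x,y)$ is the logarithm of the mean of $e^f$ on $[x,y]$. By the inequalities of Jensen and Hoeffding, it exceeds the mean of $f$ on $[x,y]$ by a number between $0$ and $(\osc_Jf)^2/8$. It remains to observe that the corresponding alternating sum of four means vanishes for every affine function.
\end{proof}

\begin{proof}[Proof of Item (2)]
Suppose first that $h$ is $C^{1+ac}$, so that $f'\in L^1(K)$. Then
$$\Delta_h(J)\leq4\inf_{\kappa\in\R}\int_J|f'-\kappa|+\Big(\int_J|f'|\Big)^2.$$
Taking $\kappa=0$ proves finiteness. The sum of the squares is at most $m\|f'\|_1\sup_{|J|\leq\eta}\int_J|f'|$, which tends to $0$. If $f_0$ is continuous with modulus of continuity $\omega$, the sum of the infima is at most $m\|f'-f_0\|_1+m|K|\,\omega(\eta)$. We conclude by the density of continuous functions in $L^1$.

Suppose now that $h$ is $C^{1+z}$. Zygmund functions are H\"older of every exponent less than $1$. Hence $f$ is also in the little Zygmund class, and $(\osc_Jf)^2=O(|J|^{3/2})$. Let $A$ be the affine function equal to $f$ on $\partial J$. Let $x\in J$ maximize $|f-A|$, and let $t$ be the distance from $x$ to $\partial J$. Since $f-A$ vanishes at $x+t$ or at $x-t$,
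$$\sup_J|f-A|\leq|f(x+t)+f(x-t)-2f(x)|.$$
Therefore $\Delta_h(J)/|J|$ is bounded and tends to $0$ uniformly as $|J|\to0$. The result follows from $\sum_n|J_n|\leq m|K|$.
\end{proof}

\section{From stable segments to intervals of bounded multiplicity}\label{s.count}

In this section, we prove the counting result on which the rest of the paper relies. No regularity is needed for it. We fix a family $\mathcal{A}$ of increasing topological charts of $\cL$ whose domains cover $\cL$, and such that $c\circ g\in\mathcal{A}$ whenever $c\in\mathcal{A}$ and $g\in\Gamma$.

\subsection{Admissible charts}

By cocompactness, there is $\delta>0$ such that every ball of radius $20\delta$ in $\wM$ lies in a box with local product structure and projects into the domain of a chart of $\mathcal{A}$. We use this $\delta$ to define $x^+$. Choose finitely many points $p_i\in\wM$ such that the translates of the balls $B(p_i,\delta)$ cover $\wM$, and charts $\xi_i\in\mathcal{A}$ defined on $\lambda(B(p_i,20\delta))$.

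\begin{defi}
An \emph{admissible chart at $x\in\wM$} is a chart $\xi_i\circ g$, where $g\in\Gamma$ satisfies $gx\in B(p_i,\delta)$. We call $i$ its \emph{type}.
\end{defi}

In terms of Lemma~\ref{l.segments}, an admissible chart at $x$ reads $\cL$ after the stable segment corresponding to $x$ has been moved into a fixed compact subset of $W^+$. Note that if $c$ is admissible at $x$ and $\gamma\in\Gamma$, then $c\circ\gamma^{-1}$ is admissible at $\gamma x$.

\begin{obse}\label{o.charts}
There exist a finite set $\mathcal{H}$ of transition maps of $\mathcal{A}$, each restricted to a compact interval, and a constant $\eta_0>0$ with the following properties. Let $c$ be admissible at $x$.
\begin{enumerate}
\item If $c'$ is admissible at $x'$ and $d(x,x')\leq2\delta$, then $c'=h\circ c$ on $\lambda(B(x,3\delta))$ for some $h\in\mathcal{H}$.
\item The set $c(\lambda(B(x,3\delta)))$ lies in a compact interval independent of $x$ and $c$. The diameter of $c(\lambda(B(x,r)))$ tends to $0$ with $r$, uniformly in $x$ and $c$.
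\item If $d(x,y)\leq\delta$, then the interval $c(\lambda(W^{uu}_\delta(y)))$ contains the $\eta_0$-neighborhood of $c(\lambda(W^{uu}_{\delta/2}(y)))$.
\end{enumerate}
\end{obse}

Indeed, if $c=\xi_i\circ g$ and $c'=\xi_j\circ g'$ are as in Item (1), then $\gamma=g'g^{-1}$ satisfies $d(\gamma p_i,p_j)\leq4\delta$. This leaves finitely many triples $(i,j,\gamma)$, and we take for $h$ the restriction of $\xi_j\circ\gamma\circ\xi_i^{-1}$ to $\xi_i(\lambda(\overline{B}(p_i,5\delta)))$. The other two items follow from the compactness of the closed balls around the $p_i$.

\subsection{Subdividing a rectangle}\label{ss.subdivide}

Let $Q$ be a rectangle in $\cP$ and let $I=\lambda(Q)=[\ell,\ell']$. Choose a strong stable arc $S\subset\wM$ that projects onto the side of $Q$ contained in $\ell$. For each $z\in S$, take the arc of $W^{uu}(z)$ that projects onto $I$. The union $\Sigma$ of these arcs is a compact lift of $Q$.

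For $T>0$, cut $\varphi^{-T}(S)$ into consecutive arcs of length $\delta$, the last one being possibly shorter. Denote their endpoints by $x_0,\dots,x_n$. Thus $x_{j+1}=x_j^+$, except perhaps for the last point. Choose an admissible chart $c_j$ at each $x_j$ and put
$$J_j=c_j(I),\qquad\mathcal{J}_T=(J_j)_{0\leq j\leq n}.$$
The lengths of the strong unstable arcs forming $\varphi^{-T}(\Sigma)$ tend uniformly to $0$. We only consider values of $T$ for which they are less than $\delta$. By Observation~\ref{o.charts}, the intervals $J_j$ are then well defined, they lie in a fixed compact interval, and
\begin{equation}\label{e.small}
\max_j|J_j|\longrightarrow0\quad\text{as }T\to+\infty.
\end{equation}

\begin{prop}\label{p.count}
\leavevmode
\begin{enumerate}
\item The multiplicity of $\mathcal{J}_T$ is bounded independently of $T$.
\item Suppose that the projection of $\Sigma$ to $M$ has a wandering neighborhood $U$, meaning that $\varphi^t(U)\cap U=\emptyset$ for all $t$ greater than some $T_1$. Then the union of the families $\mathcal{J}_T$, over all large integers $T$, has finite multiplicity.
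\end{enumerate}
\end{prop}

\begin{proof}[Proof of Item (1)]
Fix a type $i$ and a real number $s$. We must bound the number of indices $j$ such that $c_j=\xi_i\circ g_j$ is of type $i$ and $s\in J_j$.

For such an index, let $w_j$ be the point on the strong unstable arc of $\varphi^{-T}(\Sigma)$ starting at $x_j$ for which $c_j(\lambda(w_j))=s$. All the points $g_jw_j$ lie in $B(p_i,2\delta)$ and on the weak stable leaf $\xi_i^{-1}(s)$. By Item (1) of Proposition~\ref{p.classical}, they lie in a single plaque of the product box containing this ball.

Fix $r\in(0,1]$. The derivative of $\varphi^t$ along weak stable leaves is bounded for $t\geq0$, and the plaques of the box form a compact family. Hence our plaque can be covered by $N$ sets, with $N$ independent of $s$, such that
\begin{equation}\label{e.close}
d(\varphi^tw,\varphi^tw')\leq r\quad\text{for all }t\geq0
\end{equation}
whenever $w$ and $w'$ belong to the same set. It suffices to count the indices $j$ for which $g_jw_j$ lies in a given one of these sets.

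Let $j_0$ be one of these indices. For any other one $j$, the points $\varphi^Tw_j$ and $\varphi^Tw_{j_0}$ belong to $\Sigma$. Applying \eqref{e.close} with $t=T$, we get that
$$g_{j_0}^{-1}g_j\in\{\gamma\in\Gamma\mid d(\gamma\Sigma,\Sigma)\leq1\}.$$
By properness, this set is finite, and it depends only on $\Sigma$. Therefore $g_j$ takes a bounded number of values.

Finally, fix such a value $g$. The corresponding points $x_j$ lie on one strong stable leaf and in the ball $g^{-1}B(p_i,\delta)$. They are thus in a single weak stable plaque. Since an orbit meets a strong stable leaf of $\wM$ at most once, they lie on a strong stable arc of uniformly bounded length. By the spacing of the $x_j$, their number is bounded.
\end{proof}

\begin{proof}[Proof of Item (2)]
Choose $r$ so small that the closed $r$-neighborhood of $\Sigma$ projects into $U$. Consider two points $gw$ and $g'w'$ as above, coming from times $T\leq T'$ and lying in the same one of the $N$ sets. By \eqref{e.close}, the point $\varphi^Tw'$ projects into $U$. So does $\varphi^{T'}w'\in\Sigma$, and hence $T'-T\leq T_1$. For fixed $i$ and $s$, at most $N(T_1+1)$ integers $T$ can therefore contribute, and we conclude by Item (1).
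\end{proof}

\section{From an invariant atlas to a projective structure}\label{s.proj}

We now take for $\mathcal{A}$ the increasing charts of the atlas given in Theorem~\ref{t.conj}, together with their translates. Lemma~\ref{l.distortion} then applies to each of the finitely many maps in $\mathcal{H}$. Our goal is the following result.

\begin{prop}\label{p.proj}
There exist an increasing local homeomorphism $D:\cL\to\RP$ and a homomorphism $\rho:\Gamma\to\PSL$ such that $D\circ g=\rho(g)\circ D$ for every $g\in\Gamma$.
\end{prop}

We say that an unstable leaf $u$ of $\cP$ \emph{carries} a subset of $\cL$ if this subset is contained in $\lambda(u)$. Let $q$ be an increasing quadruple carried by $u$, and let $x\in\pi^{-1}(u)$. For large $T$, any admissible chart $c_T$ at $\varphi^{-T}x$ is defined on the interval spanned by $q$, and the length of the image of this interval tends to $0$. Whenever the limit exists, we put
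$$\beta_u(q)=\lim_{T\to+\infty}\cro(c_T(q)).$$

Neither the existence nor the value of this limit depends on $x$ or on the charts. Indeed, if $y\in\pi^{-1}(u)$, then $d(\varphi^{-T}x,\varphi^{-T-\tau}y)\to0$ for some $\tau$. Admissible charts at these two points differ by an element of $\mathcal{H}$, which is applied to an interval of length tending to $0$. Lemma~\ref{l.distortion} shows that the difference of the cross-ratios tends to $0$.

\begin{lemm}\label{l.independent}
Let $u$ and $u'$ be two unstable leaves carrying $q$. If $\beta_u(q)$ exists, then so does $\beta_{u'}(q)$, and they are equal.
\end{lemm}

\begin{proof}
Let $Q$ be the rectangle bounded by $u$, $u'$ and the first and last leaves of $q$. We use the notation of Subsection~\ref{ss.subdivide}. Since $d(x_j,x_{j+1})\leq\delta$, we have $c_{j+1}=h_j\circ c_j$ on $I$ for some $h_j\in\mathcal{H}$. Thus
$$|\cro(c_n(q))-\cro(c_0(q))|\leq\sum_{j=0}^{n-1}\Delta_{h_j}(J_j).$$
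By \eqref{e.small}, Proposition~\ref{p.count} and Lemma~\ref{l.distortion}, the right-hand side tends to $0$ as $T\to+\infty$. The charts $c_0$ and $c_n$ are admissible at the images under $\varphi^{-T}$ of the two endpoints of $S$. One of these endpoints lies over $u$ and the other over $u'$, which gives the result.
\end{proof}

It remains to find leaves along which the limit exists. We use half-leaves of periodic orbits, staying away from the periodic orbit itself, whose holonomy could be tangent to the identity.

\begin{lemm}\label{l.periodic}
Let $p\in\wM$ project to a periodic point of $\Phi$, and let $u$ be the unstable leaf of $\pi(p)$. Let $I$ be a compact interval carried by $u$ such that $\lambda(p)\notin I$. There is an increasing topological embedding $D_I:\mathrm{Int}(I)\to\R$ such that, for every quadruple $q$ in $\mathrm{Int}(I)$, the limit $\beta_u(q)$ exists and equals $\cro(D_I(q))$.
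\end{lemm}

\begin{proof}
Let $\tau$ be the period and let $g\in\Gamma$ satisfy $g\varphi^{-\tau}p=p$. Then $g$ acts on $\lambda(u)$ as a topological contraction towards $\lambda(p)$. Since $\lambda(p)\notin I$, the family $(g^kI)_{k\geq0}$ has finite multiplicity.

Choose $N$ such that orbit arcs of duration $\tau/N$ have length at most $\delta$. Choose admissible charts $c_n$ at the points $\varphi^{-n\tau/N}p$ so that $c_{n+N}=c_n\circ g$. They are defined on $I$ for $n$ at least some $n_0$. The intervals $J_n=c_n(I)$ satisfy $J_{n+kN}=c_n(g^kI)$, so they form a family of finite multiplicity. Writing $c_{n+1}=h_n\circ c_n$ with $h_n\in\mathcal{H}$, we get from Lemma~\ref{l.distortion} that
$$C:=\sum_{n\geq n_0}\Delta_{h_n}(J_n)<+\infty.$$
Hence $\cro(c_n(q))$ converges for every quadruple $q$ in $I$. A chart at an intermediate time differs from some $c_n$ by an element of $\mathcal{H}$, so $\beta_u(q)$ exists. Moreover,
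\begin{equation}\label{e.bounded}
|\beta_u(q)-\cro(c_{n_0}(q))|\leq C.
\end{equation}

Write $I=[a,d]$ and fix $b_0\in\mathrm{Int}(I)$. Compose $c_n$ with the projective map for which $a,b_0,d$ are sent to $0,\frac12,1$. The convergence of cross-ratios implies that the resulting maps converge pointwise to a non-decreasing map $D_I$, which sends $\mathrm{Int}(I)$ into $(0,1)$. For $a<b<c<d$, we have
$$\frac{D_I(c)-D_I(b)}{D_I(b)\,(1-D_I(c))}=\exp\beta_u(a,b,c,d).$$
The right-hand side is positive, so $D_I$ is injective. By \eqref{e.bounded}, it tends to $0$ when $b$ and $c$ converge to the same interior point, so $D_I$ is continuous on $\mathrm{Int}(I)$. The equality $\cro(D_I(q))=\beta_u(q)$ follows by passing to the limit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.proj}]
Let $I$ be a compact interval carried by some unstable leaf, and let $Q$ be a rectangle with $\lambda(Q)=I$. Take a finite set of periodic orbits as in Item (5) of Proposition~\ref{p.classical}. Infinitely many lifts of their weak unstable leaves cross $Q$. On the other hand, only finitely many lifts of these orbits meet a given compact lift of $Q$. Therefore $I$ is carried by a leaf satisfying the hypotheses of Lemma~\ref{l.periodic}.

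By Lemmas~\ref{l.independent} and~\ref{l.periodic}, the number $\beta_u(q)$ always exists and does not depend on $u$. We denote it by $\beta(q)$. Since $\Gamma$ permutes admissible charts, $\beta(gq)=\beta(q)$ for every $g\in\Gamma$.

The domains of the charts $D_I$ cover $\cL$, and in each of them the cross-ratio is given by $\beta$. A homeomorphism between intervals that preserves cross-ratios is projective. Hence these charts define a $\Gamma$-invariant oriented projective structure on $\cL$. As $\cL$ is simply connected, we may take for $D$ and $\rho$ its developing map and its holonomy.
\end{proof}

\section{From a projective structure to an algebraic flow}\label{s.alg}

In this section, we complete the proof of Theorem~\ref{t.conj}. Let $D$ and $\rho$ be given by Proposition~\ref{p.proj}. We also write $D$ for the map $D\circ\lambda$ on $\cP$. We apply Section~\ref{s.count} again, this time to the family of charts of the form $A\circ D$ with $A\in\PSL$.

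\subsection{The point missed by an unstable leaf}

\begin{lemm}\label{l.missing}
The map $D$ sends each unstable leaf $u$ of $\cP$ homeomorphically onto the complement of a point in $\RP$.
\end{lemm}

\begin{proof}
Let $x\in\pi^{-1}(u)$. The arcs
$$u_T=\pi(W^{uu}_{\delta/2}(\varphi^{-T}x))\quad\text{and}\quad u'_T=\pi(W^{uu}_{\delta}(\varphi^{-T}x))$$
exhaust $u$ as $T\to+\infty$. The map $D$ is injective on each of them, since they project into domains of admissible charts. Thus $D$ is injective on $u$, and $D(u)$ is an open interval.

Suppose that the complement of $D(u)$ is not a point. Then $D(u)$ has a Hilbert metric, in which the length of $D(u_T)$ tends to infinity. This length is at most the Hilbert length of $D(u_T)$ inside $D(u'_T)$. The latter is a projective invariant, and it is bounded by Items (2) and (3) of Observation~\ref{o.charts}. This is a contradiction.
\end{proof}

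For $x\in\cP$, let $D^*(x)$ be the point of $\RP$ missed by the unstable leaf of $x$. The map $D^*$ is equivariant and constant on unstable leaves, and $D^*(x)\neq D(x)$. It is continuous, because any compact interval carried by an unstable leaf is also carried by all nearby unstable leaves.

\begin{lemm}\label{l.constant}
If $D^*$ is constant on a non-trivial stable segment, then $\Phi$ is orbit equivalent to a suspension.
\end{lemm}

\begin{proof}
Let $\sigma$ be this segment and let $w\in\RP$ be different from $D^*(\sigma)$. For each $z\in\sigma$, a unique stable leaf with image $w$ under $D$ meets the unstable leaf of $z$. This stable leaf also meets the unstable leaves of all points of $\sigma$ close to $z$. By uniqueness, it is locally constant as a function of $z$, hence constant. All the unstable leaves through $\sigma$ thus meet the same stable leaves, and Theorem~\ref{t.fenley} applies.
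\end{proof}

\subsection{Monotonicity along stable leaves}

Let $\sigma\in W^+$. The map $D^*$ sends $\sigma$ into $\RP-\{D(\sigma)\}$, which is an oriented affine line. We identify this line with $\R$ by means of the rotation of $\RP$ that sends $D(\sigma)$ to $\infty$. Denote by $V^+(\sigma)$ and $V^-(\sigma)$ the positive and negative variations of $D^*$ on $\sigma$, and put $V=V^++V^-$. Replacing $\sigma$ with $g\sigma$ multiplies these three quantities by the same positive factor.

\begin{lemm}\label{l.variation}
We have $V(\sigma)<+\infty$ for every $\sigma\in W^+$. If $\Phi$ is not transitive, then $V(\sigma)=0$ for some $\sigma\in W^+$.
\end{lemm}

\begin{proof}
Take a rectangle $Q$ whose lower stable side is $\sigma$, and use the notation of Subsection~\ref{ss.subdivide}. For $z\in\sigma$, the point $D^*(z)$ lies outside $D(I)$. In a projective coordinate in which $D(I)$ is a bounded interval $[a,a']$, the formula
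$$e(w)=\log\frac{w-a'}{w-a}$$
defines a diffeomorphism from $\RP-D(I)$ to $\R$. Changing the coordinate only adds a constant to $e$. It suffices to estimate the variation of $e\circ D^*$ on $\sigma$.

Put $w_j=D^*(\pi(x_j))$. We compute $e(w_{j+1})-e(w_j)$ in the projective coordinate given by $c_j$, in which $[a,a']=J_j$. By Item (3) of Observation~\ref{o.charts}, the images of the unstable leaves of $x_j$ and $x_{j+1}$ both contain the $\eta_0$-neighborhood of $a$. So $w_j$ and $w_{j+1}$ lie outside this neighborhood. As soon as $|J_j|\leq\eta_0/2$, it follows that
$$|e(w_{j+1})-e(w_j)|\leq\frac{4}{\eta_0}|J_j|.$$
The points $\pi(x_j)$ form a subdivision of $\sigma$ whose mesh tends to $0$. Since $e\circ D^*$ is continuous, its variation on $\sigma$ is at most
$$\frac{4}{\eta_0}\liminf_{T\to+\infty}\sum_{J\in\mathcal{J}_T}|J|.$$
This is finite by Item (1) of Proposition~\ref{p.count}.

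If $\Phi$ is not transitive, choose $\sigma$, $Q$ and $\Sigma$ small and close to a wandering point. By Item (2) of Proposition~\ref{p.count}, the numbers $\sum_{J\in\mathcal{J}_T}|J|$ form a convergent series indexed by the integers $T$. The above lower limit is then $0$.
\end{proof}

\begin{prop}\label{p.monotone}
If $\Phi$ is not orbit equivalent to a suspension, then $D^*$ is injective on every stable leaf.
\end{prop}

\begin{proof}
By Lemmas~\ref{l.constant} and~\ref{l.variation}, the flow is transitive and $D^*$ is not constant on any stable segment. It therefore suffices to prove that $D^*$ is monotone on stable leaves.

Let $O^+$ (resp. $O^-$) be the set of points of $\cP$ having a neighborhood in their stable leaf on which $D^*$ is non-decreasing (resp. non-increasing). In a rectangle $Q$, the map $D^*$ is constant on unstable segments and takes its values in the interval $\RP-D(Q)$. So it is non-decreasing on one stable segment crossing $Q$ if and only if it is non-decreasing on all of them. It follows that $O^+$ is open and saturated by unstable leaves, and the same holds for $O^-$. These sets are also $\Gamma$-invariant. By Item (6) of Proposition~\ref{p.classical}, each of them is empty or equal to $\cP$.

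Assume, by contradiction, that both are empty. Then $V^+$ and $V^-$ are positive on all of $W^+$.

\medskip
\textbf{Claim.} There exists $\kappa>0$ such that $V^+(\sigma)\geq\kappa V(\sigma)$ for every $\sigma\in W^+$.

\medskip
The function $V^+$ is lower semicontinuous on $W^+$, being the positive variation of a continuous family of continuous functions. The function $V$ is locally bounded. Indeed, every segment close to $\sigma$ is the image, under unstable holonomy, of a subsegment of a fixed segment $\sigma'$ slightly longer than $\sigma$. We have $V(\sigma')<+\infty$, and the relevant changes of coordinate are uniformly Lipschitz on $D^*(\sigma')$. Consequently, $V^+/V$ has a positive lower bound on every compact subset of $W^+$. This ratio is $\Gamma$-invariant, and $\Gamma$ acts cocompactly on $W^+$ by Lemma~\ref{l.segments}. This proves the claim.

\medskip
Now fix a stable segment, and let $\mu^+-\mu^-$ be the Jordan decomposition of the measure $dD^*$ on it. The claim gives $\mu^+\geq\kappa\mu^-$ on every subsegment, hence on every Borel set. Since $\mu^+$ and $\mu^-$ are mutually singular, we get $\mu^-=0$. This contradicts the positivity of $V^-$.
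\end{proof}

\subsection{A homogeneous structure on $W^+$}

\begin{proof}[Proof of Theorem~\ref{t.conj}]
We may assume that $\Phi$ is not orbit equivalent to a suspension. For $(x,y)\in W^+$, put
$$\Theta(x,y)=(D(x),D^*(x),D^*(y)).$$
By Proposition~\ref{p.monotone}, this is a triple of distinct points of $\RP$. Its cyclic orientation is constant, since $W^+$ is connected. The group $\PSL$ acts simply transitively on triples of a given orientation, so we may regard $\Theta$ as a continuous $\rho$-equivariant map from $W^+$ to $\PSL$.

Locally, $D(x)$ determines the stable leaf of $x$, and $D^*(x)$ determines its unstable leaf. Once $x$ is known, $D^*(y)$ determines $y$. Thus $\Theta$ is locally injective, and it is a local homeomorphism by invariance of domain.

Pull back a left-invariant Riemannian metric by $\Theta$. The resulting metric on $W^+$ is $\Gamma$-invariant, so it is complete by cocompactness. Hence $\Theta$ is a covering map. It identifies $W^+$ with the universal cover of $\PSL$, and $\Gamma$ with a cocompact discrete group of left translations. By Lemma~\ref{l.segments}, the orbits of the flow are obtained by fixing $x$ and moving $y$. They are sent to curves along which the first two points of the triple are fixed, that is, to orbits of the diagonal subgroup acting on the right. Therefore $\Phi$ is algebraic.

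Finally, a homeomorphism from $F^s$ to a $C^2$ foliation transports the transverse $C^2$ structure of the latter to a $\Gamma$-invariant $C^2$ atlas on $\cL$. This gives the last assertion of the theorem.
\end{proof}

\section{From a nearby foliation to a homeomorphism}\label{s.approx}

To prove Theorem~\ref{t.approx}, we show that a $C^2$ foliation sufficiently close to $F^s$ is homeomorphic to $F^s$. We first construct a monotone map between the two foliations, and then prove that it is injective.

Fix a smooth unit vector field on $M$ positively transverse to $F^s$, and let $(\zeta^s)$ be its flow. For $x\in\wM$, the map $\lambda_x(s)=\lambda(\zeta^sx)$ is an increasing embedding of $\R$ in $\cL$.

\subsection{A monotone semi-conjugacy}

\begin{prop}\label{p.semi}
There exists $\epsilon>0$ with the following property. If $G$ is a $C^2$ foliation and $TG$ is $\epsilon$-close to $TF^s$, then there is a continuous $\Gamma$-invariant function $\theta:\wM\to\R$ such that:
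\begin{enumerate}
\item the map $\chi(x)=\zeta^{\theta(x)}x$ sends each leaf of the lifted foliation $\widetilde{G}$ homeomorphically onto a weak stable leaf,
\item for every $x\in\wM$, the function $s\mapsto s+\theta(\zeta^sx)$ is non-decreasing.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Choice of constants.} Recall that $F^s$ is $C^1$ \cite{HPS} and that its holonomy along orbits is exponentially expanding. We can thus choose $T$ large, and then $r_0$ small, so that the following holds.
\begin{itemize}
\item[(a)] If $d(y,\varphi^Tx)\leq r_0$, then $\lambda_y=\lambda_x\circ k$ on $[-r_0,r_0]$, where $k$ is a $C^1$ map that depends continuously on $(x,y)$ and satisfies $0<k'\leq\frac12$. Moreover, $k(0)=0$ when $y=\varphi^Tx$.
\end{itemize}
We also require that in each ball of radius $r_0$, in suitable coordinates, the plaques of any foliation close to $F^s$ be graphs of small slope. As $T$ is large and the flow contracts strong stable leaves, we can next choose $r$, much smaller than $r_0$, so that:
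\begin{itemize}
\item[(b)] If $y$ is in the weak stable plaque of $x$ and $d(x,y)\leq r$, then $d(\varphi^Tx,\varphi^{T+\tau}y)\leq r/2$ for some $\tau=O(r)$.
\item[(c)] If $d(x,y)\leq r$, then $\lambda_y([-r,r])\subset\lambda_x([-r_0,r_0])$.
\end{itemize}
Finally, choose $\eta\leq r/2$ such that $\lambda_x([0,2\eta])\subset\lambda_{\varphi^Tx}([0,r/2])$ for every $x$.

Project the generator of $\Phi$ orthogonally to $TG$. This gives a $C^1$ vector field, whose flow we denote by $(\psi^t)$. As $\epsilon\to0$, the maps $\psi^t$ converge uniformly to $\varphi^t$ for $|t|\leq T+1$. Furthermore, paths of bounded length in leaves of $G$ become uniformly close to paths in leaves of $F^s$. For $\epsilon$ small enough, we therefore have:
\begin{itemize}
\item[(a$'$)] $\lambda_{\psi^Tx}=\lambda_x\circ k_x$ on $[-r_0,r_0]$, with $0<k_x'\leq\frac12$ and $|k_x(0)|\leq\eta/2$.
\item[(b$'$)] If $y$ is in the $\widetilde{G}$-plaque of $x$ and $d(x,y)\leq r$, then some point of the $\psi$-orbit of $y$ is in the $\widetilde{G}$-plaque of $\psi^Tx$, at distance at most $r$ from $\psi^Tx$.
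\item[(c$'$)] If $0<s\leq2\eta$, then the $\widetilde{G}$-leaf of $\zeta^sx$ contains a point $\zeta^{s'}\psi^Tx$ with $0<s'\leq r$.
\end{itemize}
Let us explain why the two points in (b$'$) are in the same plaque. Apply $\psi^T$ to a short path from $x$ to $y$ in their plaque, and continue along the $\psi$-orbit for a time $O(r)$. We obtain a path in a leaf of $\widetilde{G}$. It is close to the corresponding path for $\Phi$, which has length $O(r)$, so it stays in a ball of radius $r_0$.

\medskip
\textit{Construction of $\theta$.} For $x\in\wM$, put $x_n=\psi^{nT}x$. By (a$'$), each $k_x$ is a contraction that maps each of the intervals $[-r_0,r_0]$ and $[-\eta,\eta]$ into itself. Hence the compositions $k_{x_0}\circ\cdots\circ k_{x_n}$ converge uniformly to a constant $\theta(x)\in[-\eta,\eta]$. The function $\theta$ is continuous and $\Gamma$-invariant.

Put $H(x)=\lambda_x(\theta(x))=\lambda(\chi(x))$. This is the only point of $\cL$ that belongs to all the intervals $\lambda_{x_n}([-r_0,r_0])$, and $H(x_n)=H(x)$ for every $n\geq0$. Together with (c), this gives the following criterion.
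\begin{itemize}
\item[$(\star)$] If there are points $y_n$ such that $H(y_n)=\ell$ and $d(x_n,y_n)\leq r$ for all $n\geq0$, then $H(x)=\ell$.
\end{itemize}

\medskip
\textit{Proof of Item (1).} Applying $(\star)$ to $y_n=\psi^tx_n$ with $t$ small shows that $H$ is constant along $\psi$-orbits. Let now $y$ be close to $x$ in its $\widetilde{G}$-plaque. Iterating (b$'$), we find points $y_n$ on the $\psi$-orbit of $y$ such that $d(x_n,y_n)\leq r$. By $(\star)$, we get $H(y)=H(x)$. Thus $H$ is constant on each leaf $L$ of $\widetilde{G}$.

The restriction of $\chi$ to $L$ is then the projection along the flow $\zeta$ into the weak stable leaf $H(L)$, and it moves points by at most $\eta$. It is a local diffeomorphism whose local inverses have uniformly bounded derivatives. Since $L$ is complete, it is a covering map. As $H(L)$ is a plane, it is a homeomorphism.

\medskip
\textit{Proof of Item (2).} It suffices to exclude that $H(y)<H(x)$ for some $y=\zeta^sx$ with $0<s\leq2\eta$. Assume that this happens. We construct by induction points $y_n=\zeta^{s_n}x_n$ in the $\widetilde{G}$-leaf of $y$ with $0<s_n\leq r$, starting from $y_0=y$. Given $y_n$, we have
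$$H(y)=\lambda_{x_n}(s_n+\theta(y_n))\quad\text{and}\quad H(x)=\lambda_{x_n}(\theta(x_n)).$$
The inequality $H(y)<H(x)$ gives $s_n<\theta(x_n)-\theta(y_n)\leq2\eta$. So (c$'$) provides $y_{n+1}$. By $(\star)$, we conclude that $H(x)=H(y)$, which is a contradiction.
\end{proof}

\subsection{Injectivity of the semi-conjugacy}

We will use the following result.

\begin{theorem}[G. Duminy, see \cite{CC02}]\label{t.duminy}
In a transversely orientable $C^2$ foliation of codimension one on a closed manifold, every semiproper leaf of an exceptional minimal set has a Cantor set of ends.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t.approx}]
Let $\epsilon$ be given by Proposition~\ref{p.semi}, and suppose that $G$ is a $C^2$ foliation such that $TG$ is $\epsilon$-close to $TF^s$. We will show that $\Phi$ is algebraic. Note that $G$ is transversely oriented by the flow $\zeta$.

By Item (1) of Proposition~\ref{p.semi}, each leaf $L$ of $\widetilde{G}$ is a plane. Since $\chi$ is equivariant, the stabilizer of $L$ is contained in that of $\chi(L)$, so it is trivial or infinite cyclic. The leaves of $G$ are therefore non-compact and have at most two ends. Every exceptional minimal set contains a semiproper leaf, so Theorem~\ref{t.duminy} excludes such sets. It follows that $G$ is minimal.

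Consider the set of points of $\wM$ near which $H=\lambda\circ\chi$ is constant. This set is open and $\Gamma$-invariant. It is saturated by $\widetilde{G}$, because $H$ is constant on the leaves of $\widetilde{G}$. It is not all of $\wM$, because $H$ is not constant. By minimality, it is empty.

Consequently, the non-decreasing functions $s\mapsto s+\theta(\zeta^sx)$ are strictly increasing. They are also onto, since $\theta$ is bounded. Thus $\chi$ is a bijection of every $\zeta$-orbit in $\wM$. It descends to a continuous bijection of the compact manifold $M$, hence to a homeomorphism, which sends $G$ to $F^s$. By Theorem~\ref{t.conj}, the flow $\Phi$ is algebraic.
\end{proof}

\end{document}
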